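\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\bbA}{{\mathbb A}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbF}{{\mathbb F}}
\newcommand{\bbG}{{\mathbb G}}
\newcommand{\bbL}{{\mathbb L}}
\newcommand{\bbP}{{\mathbb P}}
\newcommand{\bbQ}{{\mathbb Q}}
\newcommand{\bbZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\osp}{{\mathfrak{osp}}}
\newcommand{\one}{{\mathbf 1}}
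\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\DM}{\operatorname{DM}}
\newenvironment{pf}{\smallskip\noindent{\bf Proof.}\ }{\qed\smallskip}

\title{Motivic zeta-functions and the standard conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Let $h(X)$ be the Chow motive, with rational coefficients, of a smooth projective variety $X$. Its symmetric powers define a power series
$$\zeta_X(t)=\sum_{n=0}^\infty[\Sym^n h(X)]\,t^n$$
over the Grothendieck ring of Chow motives. For complex varieties this is the image of Kapranov's {\bf motivic zeta-function} $\sum[\Sym^nX]t^n$ \cite{dBN}. Kapranov \cite{Kap} raised the possibility that such series are always rational, so that Dwork's theorem would have a geometric explanation, valid over any field.

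In the Grothendieck ring of varieties this is false. Larsen and Lunts \cite{LL1,LL2} showed that among complex surfaces it holds only in Kodaira dimension $-\infty$, and Shein \cite{Shein} carried the negative half of their theorem into higher dimension. Over $\bbQ$ it remains false after the affine line is inverted \cite{LL3}. For Chow motives the question is open. A positive answer would follow from the finite-dimensionality conjecture of Kimura and O'Sullivan \cite{Ki}, as Andr\'e observed \cite[Ch.~13]{An}, or from the conservativity conjecture, as Bondarko proved \cite{Bo2}. In this paper we determine the exact strength of the statement:

\begin{thm}\label{main}
For smooth projective varieties over $\bbC$, the following are equivalent.
\begin{enumerate}
\item Every $\zeta_X(t)$ is rational over the Grothendieck ring of Chow motives.
\item Every $\zeta_X(t)$ is rational over the Grothendieck ring of homological motives.
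\item There is a Weil cohomology theory for which Grothendieck's standard conjectures $B$, $C$ and $D$ hold.
\item Every smooth hypersurface in projective space has finite-dimensional Chow motive.
\end{enumerate}
\end{thm}

Here $B$ is hard Lefschetz with an algebraic inverse, $C$ is the algebraicity of the K\"unneth projectors, and $D$ is the equality of homological and numerical equivalence. Condition (3) is really a statement about numerical motives (Definition~\ref{standard}). We do not prove any of the four conditions, nor do we show that the theory in (3) can be taken to be singular cohomology.

The implication from rationality to (3) holds in every characteristic. Over finite fields, where the question began, it gives the standard conjecture in its usual form:

\begin{thm}\label{charp}
Let $k$ be an algebraically closed field of infinite transcendence degree over $\bbF_p$. Suppose $\zeta_X(t)$ is rational, over Chow motives or merely over $\ell$-adic homological motives, for every smooth projective $X/k$. Then the Lefschetz standard conjecture holds in $\ell$-adic cohomology for every smooth projective variety over $\bar\bbF_p$.
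\end{thm}

By {\bf rational} we mean, as in \cite{LL3,Bo2}, a quotient of two polynomials with constant term $1$. The determinantal and pointwise notions of \cite[\S2]{LL2} are automatic for homological motives, since these are Schur-finite \cite{MW}.

The two directions of Theorem~\ref{main} rest on different ideas. For the first (\S\S2--5), we view cohomology as a point in the space of all realizations of a category of motives, and let it degenerate to a point with closed orbit. The symmetries of the limit form a supergroup. Roughly speaking, if hard Lefschetz is lost in the limit, then certain classes on a generic hypersurface section $Z$ become indistinguishable from vanishing cycles, although they have the opposite parity. The supergroup then contains $\osp(2|2)$, whose characters obey a cancellation law which no denominator of $\zeta_Z(t)$ can satisfy. If hard Lefschetz survives, the remaining odd symmetries can be removed one at a time, and what is left is numerical equivalence. The use of closed orbits to study tensor categories goes back to O'Sullivan \cite{OS}, and the device for removing an odd symmetry is due to Duflo and Serganova \cite{DS}.

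For the second direction (\S\S6--7), we show that (3) makes the determinant of a certain large family of motives algebraic. Contracting this cycle gives an identity modulo rational equivalence, and the nearby cycles of that identity kill an exterior power of the motive of any given hypersurface. The passage from hypersurfaces to all varieties by nearby cycles follows an idea of Ayoub \cite{Ay2}. In both directions we compute cycles on small powers of a generic hypersurface by spreading them over the universal family, as in the work of Voisin \cite{Vo} and of Fu, Laterveer and Vial \cite{FLV}.

Throughout, motives are contravariant and $\bbL=h^2(\bbP^1)$.

\section{An irrationality criterion}

Let $F$ be an algebraically closed field of characteristic zero. A {\bf tensor category} will be an $F$-linear, pseudo-abelian, rigid symmetric monoidal category with finite-dimensional Hom spaces and $\End(\one)=F$. Its Grothendieck ring is formed with respect to direct sums, and $\zeta_A(t)=\sum[\Sym^nA]t^n$.

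A {\bf realization} of a tensor category $\cA$ is an $F$-linear tensor functor $\omega$ to finite-dimensional super vector spaces. It need not be faithful. If $\cA$ is generated by an object $N$, the automorphisms of $\omega$ form an algebraic supergroup $G=G(\omega)$, namely the stabilizer in $\GL(\omega(N))$ of all the tensors $\omega(f)$ with $f\colon\one\to N^{\otimes a}\otimes N^{\vee\otimes b}$. We write $G_0$ for the underlying algebraic group and $\fg=\fg_0\oplus\fg_1$ for the Lie superalgebra. Morphisms of modules are always even.

The denominator of a zeta-function may involve objects about which we know nothing. The following lemma disposes of them.

\begin{lemma}\label{retract}
Let $\cB$ be a tensor category which has a faithful realization, $\cA$ the full tensor subcategory generated by one object, and $\omega$ any realization of $\cA$. Let $K(G)$ be the Grothendieck ring of the abelian category of $G(\omega)$-modules. There is an additive map $\rho\colon K_0(\cB)\to K(G)$ such that $\rho(1)=1$ and
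$$\rho([A]\,x)=[\omega(A)]\,\rho(x)\qquad(A\in\cA,\ x\in K_0(\cB)).$$
\end{lemma}

\begin{pf}
Fix $B\in\cB$. To a diagram $A\xrightarrow{f}B\xrightarrow{g}A'$ with $A,A'\in\cA$ we attach the $G$-module $\operatorname{im}\omega(gf)$. Some Schur functor kills $B$, since $\cB$ has a faithful realization. It then kills $gf$, hence the attached module, so these modules have bounded dimension. The modules attached to two diagrams are subquotients of the module attached to $A_1\oplus A_2\to B\to A_1'\oplus A_2'$. A module of maximal dimension therefore has all the others as subquotients. Let $\rho(B)$ be its class. Clearly $\rho(\one)=1$.

Every diagram for $B_1\oplus B_2$ factors through the direct sum of a diagram for $B_1$ and a diagram for $B_2$, so $\rho$ is additive. For $C\in\cA$, every diagram for $B\otimes C$ factors as
$$A\to(A\otimes C^\vee)\otimes C\to B\otimes C\to(A'\otimes C^\vee)\otimes C\to A',$$
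where the middle arrows come from a diagram for $B$. Hence $\rho(B\otimes C)=\rho(B)[\omega(C)]$.
\end{pf}

\begin{prop}\label{criterion}
In the situation of Lemma~\ref{retract}, let $M$ be a direct summand of the generator $N$ of $\cA$. Suppose $\fg$ contains a copy of $\osp(2|2)$, under which each of $\omega(M)$ and $\omega(N)$ is the sum of the standard module and a trivial module. Then $\zeta_M(t)$ is not rational over $K_0(\cB)$.
\end{prop}

\begin{pf}
The connected orthosymplectic supergroup with this Lie superalgebra lies in $G$. Its maximal torus acts on the standard module with even weights $a^{\pm1}$ and odd weights $b^{\pm1}$, so every $G$-module has a supercharacter in $\bbZ[a^{\pm1},b^{\pm1}]$.

Supercharacters become constant on setting $b=a$. Indeed, if $x$ and $y$ are root vectors for the odd roots $a/b$ and $b/a$, then $z=[x,y]$ spans the Lie algebra of the subtorus $b=a$ and commutes with $x$. Thus $z^j=[x,yz^{j-1}]$ has supertrace zero for all $j\ge1$.

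Suppose $Q(t)\zeta_M(t)$ is a polynomial, where $Q$ is a polynomial with $Q(0)=1$. Applying $\rho$ and taking supercharacters, we obtain a polynomial $q(a,b,t)$ with $q(a,b,0)=1$ such that
$$q(a,b,t)\,(1-t)^c\,\frac{(1-bt)(1-b^{-1}t)}{(1-at)(1-a^{-1}t)}$$
is a polynomial in $t$, for some $c\in\bbZ$. So $q(a,b,a^{-1})=0$. But $q(a,a,t)$ is a non-zero polynomial in $t$ with integer coefficients, and cannot vanish at $t=a^{-1}$.
\end{pf}

\section{Closed realizations}

In this section we show that any realization degenerates to one in which many invariant tensors come from morphisms. A supergroup $G$ is {\bf quasi-reductive} if $G_0$ is reductive. We use the following standard facts.

\begin{enumerate}
\item[(a)] Projective modules over a quasi-reductive supergroup remain projective under duality, tensor product with any module, and restriction to a quasi-reductive subgroup; see \cite{Se}.
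\item[(b)] Let $\Omega$ have dimension $(r|s)$. The Schur functor of the rectangle with $r$ rows and $s$ columns gives a non-zero direct summand $Q(\Omega)$ of $\Omega^{\otimes rs}$. It is a typical, hence projective, $\GL(\Omega)$-module \cite{BR,Kac}.
\item[(c)] All $\GL(\Omega)$-maps between mixed tensor powers of $\Omega$ are linear combinations of maps built from permutations, evaluation and coevaluation \cite{BR}.
\item[(d)] If an algebraic supergroup $\Gamma$ acts linearly on $Y$ and a point has stabilizer $G$, the orbit map $\Gamma/G\to Y$ is an immersion; see \cite{MZ} and \cite[\S3]{Sher}. It is therefore a closed immersion if the $\Gamma_0$-orbit is closed.
\end{enumerate}

\begin{defn}
A realization $\omega$ is {\bf closed} if $G(\omega)$ is quasi-reductive and every $G(\omega)$-map $\omega(A)\to\omega(A')$ which factors through a projective module is of the form $\omega(f)$.
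\end{defn}

\begin{prop}\label{closed}
Let $\omega$ be a realization of a tensor category generated by one object $N$, and let $J$ be a reductive group of automorphisms of $\omega$. There is a closed realization $\omega'$ with an action of $J$ such that $\omega'(A)\cong\omega(A)$ as $J$-modules for every object $A$.
\end{prop}

\begin{pf}
Put $\Omega=\omega(N)$ and $\Gamma=\GL(\Omega)$. Let $C$ be the centralizer of $J$ in $\Gamma_0$, a reductive group. Enumerate the mixed tensor powers $T_1,T_2,\ldots$ and set
$$Y_j=\bigoplus_{i\le j}\Hom(\one,T_i(N))^\vee\otimes T_i(\Omega).$$
A realization sending $N$ to $\Omega$ is the same as a compatible sequence of even points of the $Y_j$ which respects the unit, tensor products, permutations, evaluation and coevaluation. These are closed $\Gamma_0$-invariant conditions. Let $(y_j)$ correspond to $\omega$.

The closure of $Cy_j$ contains a unique closed $C$-orbit $O_j$. The image of $O_{j+1}$ in $Y_j$ is an orbit with $O_j$ in its closure. So $\dim O_j\le\dim O_{j+1}$, and in case of equality $O_{j+1}$ maps onto $O_j$. We can therefore choose compatible points $y'_j\in O_j$ for all large $j$. They define a realization $\omega'$ on which $J$ acts. The character of $J$ on the even or odd part of the image of an idempotent is a $C$-invariant function of the realization, so $\omega'(A)\cong\omega(A)$.

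Take $j$ so large that the stabilizer of $y_j'$ is $G=G(\omega')$. Since $y'_j$ is fixed by $J$ and has closed $C$-orbit, it has closed $\Gamma_0$-orbit by Luna's criterion \cite{Lu}. Thus $G_0$ is reductive by Matsushima's criterion, and $\Gamma/G\to Y_j$ is a closed immersion.

Let $Q=Q(\Omega)$ and let $w$ be an even $G$-invariant vector in $U=Q\otimes T_i(\Omega)$. It defines a $\Gamma$-equivariant morphism $\Gamma/G\to U$. As $U^\vee$ is projective, this extends to an equivariant polynomial map $Y_j\to U$. By (c), its value $w$ at $y'_j$ is built from the components of $y'_j$ by operations which make sense in any tensor category. Hence $w=\omega'(f)$ for some $f$.

Finally, a map $\omega'(A)\to\omega'(A')$ which factors through a projective module lifts along the surjection $Q\otimes Q^\vee\otimes\omega'(A')\to\omega'(A')$. The surjection comes from a morphism, and by what we have just proved so does the lift.
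\end{pf}

\section{Generic hypersurface sections}

Let $k$ be algebraically closed, of infinite transcendence degree over its prime field. Let $H^*$ be \'etale cohomology with $F=\bar\bbQ_\ell$ or, if $k=\bbC$, singular cohomology with $F=\bbC$. We write $\cH$ for the tensor category of homological motives whose morphisms are $F$-linear combinations of cycle classes.

Let $W$ be a connected smooth projective variety of dimension $2n+1\ge3$ with a very ample line bundle $\cO(1)$, defined over an algebraically closed subfield $k_0$ of finite transcendence degree. Embed in $k$ the function field $K$ of the vector space of sections of $\cO(e)$ over $k_0$. We call the resulting $i\colon Z\hookrightarrow W$ a {\bf generic section} of degree $e$. Then
$$H^*(Z)=V\oplus i^*H^*(W),\qquad V=\ker i_*\subset H^{2n}(Z),$$
and $\dim V\to\infty$ as $e\to\infty$. For large $e$, the image of the Galois group of $K$ is Zariski dense in $\operatorname{O}(V)$; see \cite[\S\S4.3--4.4]{De1} and \cite[\S2.2]{Kat}.

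Let $\cA\subset\cH$ be the full tensor subcategory generated by $N=h(W)\oplus h(Z)$. A cycle class is fixed by an open subgroup of the Galois group, so
$$J=\bbG_m\times\SO(V)$$
acts on the realization $H^*$ of $\cA$, the first factor giving the grading.

\begin{defn}
A realization $\omega$ of $\cA$ with an action of $J$ is {\bf admissible} if $\omega(A)$ is isomorphic to a $J$-submodule of $H^*(A)$, compatibly with parity, for every $A\in\cA$, and $\omega(Z)$ contains $V$.
\end{defn}

Here $\omega(Z)$ stands for $\omega(h(Z))$. An admissible realization is graded, with parity given by the degree. The graded algebra $\omega(W)$ lives in non-negative degrees and has only the scalars in degree $0$. The group $\SO(V)$ acts trivially on $\omega(W)$ and on a complement of $V$ in $\omega(Z)$.

Put $b=\dim H^*(W)$. We now fix $e\ge2b^2$ so large that the monodromy is as above and $\dim V>2b^2$.

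\begin{lemma}\label{taut}
For $a\ge0$ and $j\le2b^2$, the algebraic classes on $W^a\times Z^j$ are spanned by the direct images, under partial diagonals $Z^l\to Z^j$, of restrictions to $W^a\times Z^l$ of algebraic classes on $W^{a+l}$.
\end{lemma}

\begin{pf}
An algebraic class is invariant under $\SO(V)$, hence under $\operatorname{O}(V)$ because $j<\dim V$. By averaging, it is represented by a cycle defined over $K$. Stratify $W^a\times Z^j$ according to which of the $j$ points coincide. Any $l\le j$ distinct points impose independent conditions on $\cO(e)$. So a stratum with $l$ distinct points is the generic fiber of a family whose total space is a vector bundle over an open subset of $W^{a+l}$. The Chow groups of the stratum are therefore generated by restrictions from $W^{a+l}$, and the localization sequence gives the lemma.
\end{pf}

\begin{lemma}\label{shape}
Let $\omega$ be admissible, $1\le j\le b^2$, and $f\in\End(h(W^a\times Z^j))$. Then
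$$\omega(f)=\sum_{\sigma\in S_j}\phi_\sigma\otimes\sigma+\nu+\lambda,$$
where the $\phi_\sigma$ are linear endomorphisms of $\omega(W^a)$, the map $\nu$ strictly raises the degree in the factor $\omega(Z^j)$, and $\lambda$ is a sum of $G(\omega)$-maps factoring through Tate twists of modules $\omega(W^{a'}\times Z^{j'})$ with $j'<j$. If $j=1$, then $\lambda$ vanishes on $\omega(W^a)\otimes\ker i_*$.
\end{lemma}

\begin{pf}
By Lemma~\ref{taut}, we may suppose $f$ is given by a partition of the $j$ source factors and $j$ target factors into $l$ blocks, together with a class $\gamma$ on $W^{2a+l}$. Let $j'$ be the number of blocks meeting both source and target. By the projection formula, $f$ factors through the map which restricts to the diagonal in the source part of each block and then applies $i_*$ for each block lying entirely in the source. If $j'<j$, this gives a term $\lambda$.

If $j'=j$, the partition is a permutation $\sigma$, and $\omega(f)$ is $\sigma$ composed with the operator in which the component of $\omega(\gamma)$ in $\omega(W^j)$ acts by multiplication. The part of $\omega(\gamma)$ of degree $0$ in $\omega(W^j)$ contributes $\phi_\sigma\otimes\sigma$, and the rest contributes $\nu$.
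\end{pf}

\begin{prop}\label{split}
Suppose $\zeta_Z(t)$ is rational over $K_0(\cH)$, and let $\omega$ be closed and admissible, with $G=G(\omega)$. Then $\fg_1$ commutes with $\SO(V)$, and there is a decomposition of $G$-modules
$$\omega(Z)=V'\oplus R$$
in which $V'$ is purely even and $V\subset\ker i_*\subset V'$.
\end{prop}

\begin{pf}
{\it Step 1.} Odd elements of $\fg$ act as zero on the line $\omega(\bbL)$, so they preserve the Poincar\'e pairing on $\omega(Z)$. Thus $\fg_1\subset\mathfrak{gl}(\omega(W))\oplus\osp(\omega(Z))$. The only non-trivial $\SO(V)$-isotypic component of the odd part of this sum is $V\otimes\omega(Z)_{\rm odd}$. Its intersection with $\fg_1$ is $V\otimes U$ for a subspace $U$ of the symplectic space $\omega(Z)_{\rm odd}$.

If $U$ contained a hyperbolic plane, the tensor product of this plane with a hyperbolic plane in $V$ would generate a copy of $\osp(2|2)$, contrary to Proposition~\ref{criterion}. So $U$ is isotropic. The brackets of elements of $V\otimes U$ then span $\Sym^2U\subset\mathfrak{sp}(\omega(Z)_{\rm odd})$. This consists of nilpotent endomorphisms and is an ideal in the Lie algebra of the centralizer of $\SO(V)$ in $G_0$. That centralizer is reductive, so $U=0$. Hence $\fg_1$ commutes with $\SO(V)$.

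{\it Step 2.} As $V$ occurs just once in $\omega(Z)$, we have $\omega(Z)=V'\oplus R$, where $V'$ is the irreducible $G_0$-submodule containing $V$, and $R$ is the largest $G_0$-submodule on which $\SO(V)$ acts trivially. The space $V'$ is even. By Step~1, $\fg_1$ preserves $R$ and kills $V$. It therefore kills $V'$, and the decomposition is $G$-stable. Also $V\subset\ker i_*$, by equivariance.

{\it Step 3.} We claim that some $\omega(W^a)$ has a non-zero projective direct summand. Since $G\subset\GL(V')\times\GL(R\oplus\omega(W))$ and the first factor is a reductive group, $Q(R\oplus\omega(W))$ is a projective $G$-module by (a) and (b) of \S3. As $\dim R\le b$, it is a summand of a tensor power of $\omega(N)$ of order at most $b^2$. So for some $a$ and some $j\le b^2$, the module $\omega(W^a\times Z^j)$ has an indecomposable projective summand $P$ on which $\SO(V)$ acts trivially. Choose $j$ minimal, and suppose $j\ge1$.

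Since $\omega$ is closed, a projector $\epsilon$ onto $P$ has the form given in Lemma~\ref{shape}. Let $v_1,\ldots,v_j$ be a basis of an isotropic subspace of $V$. There is a cocharacter of $\SO(V)$ with weights $0,\pm1$ on $V$ and weight $1$ on each $v_i$. A vector $w\otimes v_1\otimes\cdots\otimes v_j$ has weight $j$, so it is killed by both $\epsilon$ and $\lambda$. Taking the component of degree $2nj$ in $\omega(Z^j)$, we find
$$\sum_\sigma\phi_\sigma(w)\otimes\sigma(v_1\otimes\cdots\otimes v_j)=0.$$
Hence every $\phi_\sigma$ is zero and $\epsilon=\nu+\lambda$. Now $\nu$ is a nilpotent $G$-map. Raising $\epsilon$ to a high power, we see that it factors through a sum of twists of modules $\omega(W^{a'}\times Z^{j'})$ with $j'<j$. By Krull--Schmidt, a twist of $P$ is a summand of one of these. This contradiction shows that $j=0$.

{\it Step 4.} Let $\epsilon$ be a projector of $\omega(W^a)$ onto $P$, and $\pi$ the projector of $\omega(Z)$ onto $V'$. Then $\epsilon\otimes\pi$ factors through a projective module, so
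$$\epsilon\otimes\pi=\phi\otimes1+\nu+\lambda$$
as in Lemma~\ref{shape}. Since $\pi$ preserves degrees, $\epsilon(w)\otimes\pi(z)=\phi(w)\otimes z$ for all $w$ and all homogeneous $z\in\ker i_*$. Taking $z\in V$ gives $\phi=\epsilon\ne0$. Therefore $\pi$ is the identity on $\ker i_*$.
\end{pf}

\section{Irrationality theorems}

In this section we show that a failure of the standard conjectures produces an irrational zeta-function. Recall that numerical motives form a semisimple abelian category \cite{Ja}.

\begin{defn}\label{standard}
The standard conjectures hold {\bf numerically} over $k$ if the category of numerical motives has a tensor grading by weights such that:
\begin{enumerate}
\item[(S1)] $\bbL$ has weight $2$, and the trace of the identity of a non-zero motive of weight $i$ has sign $(-1)^i$;
\item[(S2)] for every ample class $L$ on a smooth projective variety $X$ of dimension $n$, the maps $L^{n-i}\colon h^i(X)\otimes\bbL^{n-i}\to h^{2n-i}(X)$, $i\le n$, are isomorphisms.
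\end{enumerate}
\end{defn}

This is equivalent to condition (3) of Theorem~\ref{main}. A Weil cohomology satisfying $B$, $C$ and $D$ gives such a grading. Conversely, by (S1) and Deligne's criterion \cite[Th\'eor\`eme~7.1]{De2}, numerical motives are Tannakian after the usual change of signs, and any fiber functor gives a cohomology theory as in (3).

\begin{thm}\label{negative}
Let $X$ be a connected smooth projective variety of dimension $n\ge1$ over $k$, with a very ample class $L$, and let $E$ be a plane cubic curve. Let $Z$ be a generic section of large degree of $W=X\times X\times E$, for the product polarization. If $\zeta_Z(t)$ is rational over $K_0(\cH)$, then:
\begin{enumerate}
\item[(i)] the tensor category of numerical motives generated by $h(X)$, with coefficients in $F$, has a tensor grading which satisfies (S1), and satisfies (S2) for $(X,L)$;
\item[(ii)] if the K\"unneth projectors of $H^*(X)$ are algebraic, the Lefschetz standard conjecture holds for $H^*(X)$.
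\end{enumerate}
\end{thm}

\begin{pf}
The motives $h(X)$ and $h(E)$ lie in $\cA$. Consider the admissible realizations such that
\begin{equation}\label{weak}
i_*\colon\omega^{m-2}(Z)\to\omega^m(W)\ \text{is surjective for all odd }m>2n+1.
\end{equation}
By weak Lefschetz, $H^*$ is one. Choose one for which $\omega(N)$ has minimal dimension. Proposition~\ref{closed} gives a closed admissible realization with the same graded dimensions. In it $i_*$ is injective in odd degrees, by Proposition~\ref{split}, so (\ref{weak}) holds by a count of dimensions. We may thus assume that our minimal $\omega$ is closed. We keep the notation of Proposition~\ref{split}.

{\it Step 1: $\omega(X)$ satisfies hard Lefschetz.} By duality, $i^*$ is surjective in odd degrees. Hence $i_*i^*$, which is multiplication by $e$ times the polarization, maps onto $\omega^m(W)$ for odd $m>2n+1$. It respects the decomposition of $\omega(W)$ given by $h(E)=h^1\oplus(h^0\oplus h^2)$. The space $\omega(h^1(E))$ is non-zero, has degree $1$, and is killed by the polarization of $E$. So $L\otimes1+1\otimes L$ maps onto the part of degree $m$ of $\omega(X)^{\otimes2}$ for every even $m>2n$.

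The graded $F[L]$-module $\omega(X)$ is a sum of cyclic modules. Call such a module a string, and call the average of its lowest and highest degrees its center. By Poincar\'e duality the centers are symmetric about $n$. In the tensor square of a string of length $l$ and center $c$, the parts of degrees $2c-2$ and $2c$ have dimensions $l-1$ and $l$. So no center exceeds $n$, and all centers equal $n$.

{\it Step 2: $G_0$ preserves the grading of $\omega(W)$.} It preserves the line spanned by $L$ in $\End(\omega(X))$, hence the monodromy filtration of $L$. By Step~1 this is the filtration by the subspaces $\omega^{\ge i}(X)$. The image of $G_0$ in $\GL(\omega(X))$ is reductive, so it acts faithfully on the associated graded space, where it commutes with $\bbG_m$. Thus $G_0$ preserves the grading of $\omega(X)$. It preserves that of $\omega(E)$ because $h(E)$ has a K\"unneth decomposition.

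{\it Step 3: $\fg_1=0$.} Otherwise choose a homogeneous $x\ne0$ in $\fg_1$. Its degree is odd, so $x^2=\frac12[x,x]\in\fg_0$ has non-zero degree, and kills $\omega(W)$ by Step~2. It then kills $R$, on which $i_*$ is injective. As $x$ kills $V'$, we have $x^2=0$. By the K\"unneth formula,
$$\omega_x(A)=\ker(x\mid\omega(A))\big/x\,\omega(A)$$
is again a realization \cite{DS}. The group $J$ normalizes the line $Fx$, so it acts on $\omega_x$, and $\omega_x$ is admissible.

We check (\ref{weak}) for $\omega_x$. Let $w\in\omega^m(W)$ with $xw=0$, for odd $m>2n+1$. Then $w=i_*z$ with $z$ odd, so $z\in R$ and $xz\in R\cap\ker i_*=0$. This proves (\ref{weak}). But $\omega_x(N)$ is smaller than $\omega(N)$, a contradiction.

{\it Step 4.} Now $G$ is a reductive group, so all its modules are projective and $\omega$ is a full functor to $G$-modules. If $f\colon\one\to A$ has $\omega(f)\ne0$, then $\omega(f)$ has a left inverse, and so has $f$. Thus $\omega$ kills exactly the numerically trivial morphisms. For $A$ in the category generated by $h(X)$, the projectors onto the $\omega^i(A)$ are $G$-maps by Step~2. They define a tensor grading of the numerical quotient, which satisfies (S1) by admissibility and (S2) by Step~1. This proves (i).

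For (ii), let $h^i(X)\in\cH$ be the K\"unneth components. By admissibility $\omega(h^i(X))=\omega^i(X)$. By fullness there is a correspondence $\theta$ from $h^{2n-i}(X)$ to $h^i(X)$ such that $u=\theta L^{n-i}$ satisfies $\omega(u)=1$. Traces do not depend on the realization, so every power of $u$ has the same trace on $H^i(X)$ as the identity. Hence $u$ is unipotent and $\theta\colon H^{2n-i}(X)\to H^i(X)$ is bijective. As bijectivity is an open condition, we may take $\theta$ with rational coefficients. This is the Lefschetz standard conjecture \cite[Theorem~2.9]{Kl}.
\end{pf}

\begin{cor}\label{numerical}
If $\zeta_Z(t)$ is rational over $K_0(\cH)$ for all smooth projective $Z/k$, then the standard conjectures hold numerically over $k$.
\end{cor}

\begin{pf}
The projectors $\pi_i$ of $h(X)$ given by Theorem~\ref{negative} are central, and the images of the sums $\sum_{j\ge i}\pi_j$ form the monodromy filtration of $L$. They are therefore determined by $L$, and in particular have rational coefficients.

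Given a second pair $(X',L')$, apply the theorem to the product. The tensor product of strings with centers $c$ and $c'$ is a sum of strings with center $c+c'$, so hard Lefschetz for the product implies it for each factor. The grading obtained from $X\times X'$ thus agrees with those obtained from $X$ and $X'$. It follows that these gradings are independent of the polarization and compatible with products and correspondences.
\end{pf}

Over $\bar\bbF_p$ the K\"unneth projectors are algebraic, by the theorem of Katz and Messing \cite{KM}. So Theorem~\ref{charp} follows from Theorem~\ref{negative}(ii).

\section{Determinants}

From now on $k=\bbC$. Until Theorem~\ref{positive}, motives have complex coefficients. We use the triangulated categories $\DM(S)$ of constructible motives, their six operations and their Betti realization \cite{Ay1,Ay3,CD}. For $\pi\colon U\to\operatorname{Spec}\bbC$ we write $h(U)=\pi_*\one$, $h_c(U)=\pi_!\one$ and $h_c(U,\cL)=\pi_!\cL$.

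Chow motives form the heart of a weight structure on $\DM(\bbC)$, and the two categories have the same Grothendieck ring \cite{Bo1}. In particular $\Hom(P,P'[j])=0$ for Chow motives $P,P'$ and $j>0$. If $U$ is smooth, $h_c(U)$ has weights $\le0$ and $h(U)$ has weights $\ge0$. If $\bar U$ is a compactification with simple normal crossing boundary $\bigcup B_j$, the weight complex of $h_c(U)$ is $h(\bar U)\to\bigoplus h(B_j)\to\cdots$, and that of $h(U)$ is dual to it up to a twist \cite{GS}. For affine $U$ we always choose $\bar U$ so that the boundary supports an ample divisor.

At a point $s$ of a smooth curve, with a chosen local parameter, Ayoub defines the nearby cycles $\Psi_s$ and their unipotent part $\Upsilon_s$; see \cite[Ch.~3]{Ay1} and \cite[\S\S10--11]{Ay4}. Both commute with proper direct images and with the Betti realization. The functor $\Psi_s$ is a tensor functor and is unchanged by ramified base change. Its direct summand $\Upsilon_s$ equals $i^*j_*(-\otimes\cL og)$, where $\cL og$ is a colimit of iterated extensions of Tate motives, and there is a triangle
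$$i^*j_*\to\Upsilon_s\to\Upsilon_s(-1).$$
With complex coefficients $\Psi_s$ has a tensor grading by the characters of finite order of the local monodromy group. The piece of character $\eta$ is $\Upsilon_s$ applied to the Kummer twist by $\eta^{-1}$.

We call an object of $\DM(\bbC)$ {\bf clean} if its identity factors through the natural map $h_c(U)\to h(U)$ for some smooth affine $U$. It is then a summand of $h(\bar U)$, hence a Chow motive. Let $\cP\subset\cH$ be the full subcategory of direct summands of sums of Tate twists of clean motives. It is stable under tensor products.

\begin{lemma}\label{semisimple}
The category $\cP$ is semisimple abelian.
\end{lemma}

\begin{pf}
The cohomology of a clean motive lies in the image of $H_c^{\dim U}(U)$ in $H^{\dim U}(\bar U)$, so it is primitive. The same is true of its dual. A morphism between twists of clean motives is therefore a primitive algebraic class of middle degree on some $\bar U\times\bar U'$. If it is non-zero, it pairs non-trivially with its complex conjugate, by the Hodge--Riemann relations. So $\cP$ has no numerically trivial morphisms other than $0$, and \cite{Ja} applies.
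\end{pf}

The next proposition is the only place where the standard conjectures are used. The motive $A$ in its proof is constructed in the spirit of \cite{Wi}.

\begin{prop}\label{constant}
Assume the standard conjectures hold numerically. Let $S\subset\bbP^1$ be finite and non-empty, $C=\bbP^1\setminus S$, and $\pi\colon U\to C$ smooth and affine of relative dimension $w$. Let $\cD$ be a direct summand of both $\pi_!\one$ and $\pi_*\one$, whose realization is the constant sheaf of rank one in degree $w$. Suppose that for each $s\in S$, the object $T_s=\Upsilon_s\cD$ is a Chow motive with image in $\cP$. Then the $T_s$ are isomorphic to one another in $\cH$.
\end{prop}

\begin{pf}
Let $T=\bigoplus T_s$, and let $M_!$ and $M_*$ be the two direct images of $\cD$ to a point. They are summands of $h_c(U)$ and $h(U)$ respectively. Every map $T\to T(-1)=T\otimes\bbL[2]$ is zero, so the cone of $M_!\to M_*$ is $T\oplus(T\otimes\bbL)[1]$. Let $A$ be the fiber of $M_*\to(T\otimes\bbL)[1]$. There are triangles
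$$M_!\to A\to T,\qquad T\otimes\bbL\to A\to M_*.$$
By the first $A$ has weights $\le0$, and by the second it has weights $\ge0$. So it is a Chow motive. The first triangle also shows that $H^*(A)=H^{*-w}(\bbP^1)$, and that each map $H^*(A)\to H^*(T_s)$ is surjective with kernel $H^{w+2}(A)$. By Lemma~\ref{semisimple}, it is enough to prove that $A$ lies in $\cP$.

The weight complex of $M_!$ is $A\to T$. In numerical motives, therefore, $\ker(A\to T)$ is a summand of the kernel of $h(\bar U)\to\bigoplus h(B_j)$. The latter is killed by an ample class, so by (S2) its weights, in the sense of Definition~\ref{standard}, are $\ge\dim U=w+1$. Dually, the cokernel of $T\otimes\bbL\to A$ has weights $\le w+1$. A simple numerical summand of $A$ which does not occur in $T\oplus(T\otimes\bbL)$ would thus have weight $w+1$. But it lifts to a summand of $A$ in $\cH$, whose cohomology has the parity of $w$. This contradicts (S1).

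Hence there are maps $A\to P\to A$ with $P\in\cP$ whose composite is $1+u$, with $u$ numerically trivial. The positive powers of $u$ have trace zero on $H^*(A)$, which is of one parity. So $u$ is nilpotent in $\cH$, and $A$ is a summand of $P$.
\end{pf}

We apply this to cyclic covers of affine space. Fix $m\ge2$, a non-singular form $f_e$ of degree $e\ge3$ in $m$ variables, a prime $p>r:=(e-1)^m$, and a non-trivial character $\chi$ of $\mu_p$. For a function $f$, let $\cL_\chi(f)$ be the $\chi$-part of the direct image from the cover $w^p=f$; it vanishes where $f=0$. For a polynomial $f$, put
$$M(f)=h_c(\bbA^m,\cL_\chi(f)).$$
If such a Kummer motive is defined on the complement of a simple normal crossing divisor, its direct image $j_*$ vanishes on every component along which it is ramified.

Let $B$ be the variety of polynomials $f$ with leading form $f_e$ such that $f=0$ is smooth. Over $B$, the closure of $f=0$ and the hyperplane at infinity form a relative normal crossing divisor, and $\cL_\chi(f)$ is ramified along both. So the two direct images of $\cL_\chi(f)$ to $B$ agree; call them $M$. The motive $M$ is a summand of the motive of a smooth projective family over $B$, a toroidal resolution of the cover. Its fibers $M(f)$ are clean. Its realization is a local system in degree $m$, of rank $r$ by a count of Euler characteristics.

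In what follows, $\Lambda^a$ denotes the exterior power if $m$ is even and the symmetric power if $m$ is odd.

\begin{lemma}\label{limit}
Let $f$ have leading form $f_e$. Suppose that $f=0$ is smooth except at one point, where the initial form $f_d$ is non-singular of degree $d$, with $2\le d<e$. Then for the family $f-s^d$,
$$\Psi_0M=M(f)\oplus M(f_d-1).$$
Both summands are clean, and their characters are $1$ and $\chi^d$.
\end{lemma}

\begin{pf}
Blow up the singular point of the fiber $s=0$ in $\bbP^m\times\bbA^1$. The special fiber becomes $Y_1+Y_2$, with $Y_2\cong\bbP^m$ exceptional. Near it, $Y_1$, $Y_2$, the hyperplane at infinity and the strict transform of $f=s^d$ have normal crossings, and $f-s^d$ has order $0$, $d$, $-e$ and $1$ along them. The unipotent nearby cycles of $\cL_\chi(f-s^d)\otimes\cL_{\eta}(s)^{-1}$ vanish on each of these divisors along which this motive is ramified. It is unramified along $Y_1$ only for $\eta=1$, and along $Y_2$ only for $\eta=\chi^d$. In these two cases the nearby cycles are $\cL_\chi(f)$ and $\cL_\chi(f_d-1)$ on the open strata of $Y_1$ and $Y_2$, extended by zero. Each is ramified along the whole boundary of its stratum, which is affine.
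\end{pf}

The group $H_1(B,\bbZ)$ is generated by loops around the components of the discriminant, and these act quasi-unipotently. So the realization of $\Lambda^rM$ has finite monodromy. Let $\kappa$ be the corresponding Artin motive of rank one on $B$, and put
$$\cD=\Lambda^rM\otimes\kappa^{-1},\qquad D_0=\Lambda^rM(f_e-1),\qquad K=\bbC(B).$$

\begin{prop}\label{det}
Assume the standard conjectures hold numerically. There are morphisms $\theta\colon(D_0)_K\to\cD_K$ and $\theta'\colon\cD_K\to(D_0)_K$ of Chow motives over $K$ which are mutually inverse in cohomology.
\end{prop}

\begin{pf}
Let $f\in B$ be very general; it is a Morse function with distinct critical values. Restrict $\cD$ to the line $f-t$, and let $S$ consist of $0$, $\infty$ and the critical values. As $U$ we take the fiber product of $r$ copies of $\{w^p=f-t\ne0\}$ and a cover trivializing $\kappa$.

At each $s\in S$, the motive $\Upsilon_s\cD$ is a summand of $\Lambda^r\Psi_sM$ with the same cohomology. At a critical value, $\Psi_sM$ is a sum of clean motives by Lemma~\ref{limit} with $d=2$. We have $\Psi_0M=M(f)$. Finally $\Psi_\infty M=M(f_e-1)$, since the substitution $t=u^{-e}$, $x=y/u$ turns $f(x)-t$ into $u^{-e}(f_e(y)-1+O(u))$. By Proposition~\ref{constant}, $\Lambda^rM(f)\cong D_0$ in $\cH$.

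As $f$ is very general, this gives $\theta$ and $\theta'$ over a finite extension of $K$. The realization of $\cD$ is constant, so averaging over conjugates does not change their cohomology classes.
\end{pf}

\section{Rationality theorems}

The next lemma allows us to turn the cohomological information in Proposition~\ref{det} into a rational equivalence.

\begin{lemma}\label{perm}
If $2q\le e$, the endomorphisms of the Chow motive $M_K^{\otimes q}$ are spanned by the permutations.
\end{lemma}

\begin{pf}
Let $U$ be the variety $w^p=f(x)\ne0$ over $K$. Since $M_K$ is the $\chi$-part of both $h_c(U)$ and $h(U)$, the endomorphisms form the part of $\operatorname{CH}^{mq}(U^{2q})\otimes\bbC$ on which $q$ of the factors of $\mu_p^{2q}$ act by $\chi$ and the other $q$ by $\chi^{-1}$.

Stratify $U^{2q}$ according to the coincidences among $x_1,\ldots,x_{2q}$. Polynomials of degree $<e$ take arbitrary values at $2q$ distinct points. So each component of a stratum with $l$ blocks is the generic fiber of a family whose total space is an affine bundle over an open subset of $(\bbA^m\times\bbG_m)^l$. Hence the Chow groups of $U^{2q}$ are spanned by the closures of these components. Those of codimension $mq$ have $l=q$.

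A component is stable under the diagonal $\mu_p$ of each block. It therefore contributes nothing if some block is a singleton, or a pair carrying the same character twice. The remaining components are the graphs of permutations and their translates by $\mu_p^{2q}$.
\end{pf}

\begin{thm}\label{hyper}
If the standard conjectures hold numerically over $\bbC$, then every smooth hypersurface $Y\subset\bbP^{m-1}$ has finite-dimensional Chow motive.
\end{thm}

\begin{pf}
Let $f_d$ be the equation of $Y$; we may assume $d\ge2$. The motive $\Phi=M(f_d-1)$ has cohomology of dimension $\mu=(d-1)^m$. Put $q=\mu+1$ and $e=2q$. Choose $f_e$ general, so that $f_e+f_d=0$ is smooth away from the origin, and choose $p$ and $\chi$ as in \S6. We first show that $\Lambda^q\Phi=0$.

Regard $\phi=\theta\theta'\in\End(\cD_K)=\End(\Lambda^rM_K)$ as an endomorphism of $M_K^{\otimes r}$, and let $\operatorname{Tr}_{r-q}$ denote the partial trace over the last $r-q$ factors. Let $\epsilon_q$ be the projector defining $\Lambda^q$. By Lemma~\ref{perm}, $\operatorname{Tr}_{r-q}\phi$ is a combination of permutations. It is unchanged by composition with $\epsilon_q$, so
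\begin{equation}\label{contract}
\operatorname{Tr}_{r-q}\phi=c\,\epsilon_q
\end{equation}
modulo rational equivalence. Here $c\ne0$, because $\phi$ has trace $\pm1$.

All the motives involved come from smooth projective families over $B$. We may therefore specialize $\theta$, $\theta'$ and (\ref{contract}) to the generic point of the curve $f_e+f_d-s^d$ \cite[\S20.3]{Fu}, and then apply the tensor functor $\Psi_0$. By Lemma~\ref{limit}, $\Psi_0M=M'\oplus\Phi$ with characters $1$ and $\chi^d$. Thus
$$\Psi_0\cD=\bigoplus_{a=0}^r\Lambda^a\Phi\otimes\Lambda^{r-a}M'\otimes\Psi_0\kappa^{-1}.$$
Since $p>r$, these summands have distinct characters. The summand $a=\mu$ carries the cohomology, so its character is trivial. As $D_0$ is constant, $\Psi_0\theta$ lands in this summand.

Let $\pi$ be the projector of $\Psi_0M$ onto $\Phi$. Since $q>\mu$, we obtain $(\pi^{\otimes q}\otimes1)\circ\Psi_0\phi=0$. By (\ref{contract}), $\pi^{\otimes q}\epsilon_q=0$. That is, $\Lambda^q\Phi=0$.

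Now let $\tilde\bbA$ be the blow-up of $\bbA^m$ at the origin, a line bundle over $\bbP^{m-1}$. The motive
$$h_c(\tilde\bbA,\cL_\chi(f_d-1))=\Phi\oplus\bbL\oplus\cdots\oplus\bbL^{m-1}$$
is finite-dimensional. Consider its summand of invariants under the scalar action of $\mu_d$. Over the complement of $Y$, the quotient $\tilde\bbA/\mu_d$ is a trivial line bundle with coordinate $u=f_d$, and $h_c(\bbA^1,\cL_\chi(u-1))=0$. Over $Y$ the Kummer motive is constant. So the summand is $h(Y)\otimes\bbL$, and $h(Y)$ is finite-dimensional \cite{Ki}.
\end{pf}

We return to rational coefficients. The motive of a smooth hypersurface is the sum of powers of $\bbL$ and a primitive part with cohomology in one degree. Finite-dimensionality means that the primitive part is killed by an exterior or symmetric power. This does not depend on the field of coefficients, and can be checked after any extension of the ground field.

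\begin{thm}\label{positive}
If every smooth complex hypersurface has finite-dimensional Chow motive, then every complex variety has rational zeta-function over the Grothendieck ring of Chow motives.
\end{thm}

\begin{pf}
The classes with rational zeta-function form a $\bbZ[\bbL^{\pm1}]$-submodule $\mathcal R$ of the Grothendieck ring. Zeta-functions are multiplicative in distinguished triangles \cite{Gu}, so $\mathcal R$ contains the class of every object of $\DM(\bbC)$ which is killed by an exterior or symmetric power. We show that $[X]=[h_c(X)]$ lies in $\mathcal R$ by induction on $n=\dim X$, the case $n=0$ being clear. By the induction hypothesis, the class of an irreducible $n$-fold modulo $\mathcal R$ is a birational invariant, which vanishes on ruled varieties.

We may therefore assume that $X$ is an irreducible hypersurface $f=0$ in $\bbP^{n+1}$. Let $g$ be a general form of the same degree, and let $Y$ be the hypersurface $f=tg$ over $\bbC(t)$. It is smooth, and $\bbC(t)$ embeds in $\bbC$, so $h(Y)$ is a sum of motives killed by exterior or symmetric powers. The same is then true of $\Psi_0h(Y)$ and of $\Upsilon_0h(Y)$. Hence $[\Upsilon_0h(Y)]\in\mathcal R$.

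Resolve the family $f=tg$ over $t=0$, so that the special fiber has simple normal crossings. One component is birational to $X$ and has multiplicity one. The total space maps birationally to $\bbP^{n+1}$ and the other components are exceptional for this map, so they are ruled.

On each connected stratum of the special fiber, $i^*j_*\one$ is an iterated extension of shifted Tate motives, by purity. The constructible motive $\Upsilon\one=i^*j_*\cL og$ is a retract of such an extension, hence is itself one. On the open stratum $X^\circ$ of the component birational to $X$, the family is smooth and $\Upsilon\one=\one$. Consequently $[\Upsilon_0h(Y)]-[X^\circ]$ is a $\bbZ[\bbL^{\pm1}]$-combination of classes of ruled $n$-folds and of varieties of smaller dimension. So $[X]\in\mathcal R$.
\end{pf}

This completes the proof of Theorem~\ref{main}. That (1) implies (2) is trivial, (2) implies (3) by Corollary~\ref{numerical}, (3) implies (4) by Theorem~\ref{hyper}, and (4) implies (1) by Theorem~\ref{positive}.

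\section{Virtual finiteness and singular cohomology}

In \cite[\S4]{LL2}, an element of a $\lambda$-ring is called virtually finite if it is a difference of two elements whose $\lambda$-series are polynomials. This is formally stronger than rationality of the zeta-function. The proof of Theorem~\ref{positive} applies unchanged to the submodule of virtually finite classes. The conditions of Theorem~\ref{main} are therefore also equivalent to the virtual finiteness of every complex variety in the Grothendieck ring of Chow motives.

If these conditions hold, Theorem~\ref{negative}(ii) gives the Lefschetz standard conjecture in singular cohomology for each variety whose K\"unneth projectors are algebraic. Without that hypothesis, Step~3 of the proof may replace singular cohomology by something smaller, and we do not know how to exclude this.

\begin{question}
If the standard conjectures hold numerically over $\bbC$, do they hold for singular cohomology?
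\end{question}

Resolution of singularities is used in \S\S6--7, but not in \S\S2--5.

\begin{question}
Does Theorem~\ref{main} hold in positive characteristic?
\end{question}

\end{document}
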